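# The order of magnitude of $r(4,k)$ and of the Ramsey multiplicity of $(K_4,K_k)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $r(4,k)=\Theta(k^3/\log^2k)$, so the 1980 upper bound of Ajtai, Komlós and Szemerédi is tight up to a constant factor. We also show that the balanced Ramsey multiplicity constant of Moss and Noel satisfies $c(K_4,K_k)^{1/k}=\Theta(\log^2k/k^2)$. Both results follow from a general theorem: in polynomially sparse $(n,d,\lambda)$-graphs, the Alon–Rödl bound on the number of independent $k$-sets holds from $k=O((n/d)\log n)$ onwards, rather than from $(n/d)\log^2n$.

## 1. Introduction

The Ramsey number $r(s,k)$ is the least $N$ such that every $N$-vertex graph contains $K_s$ or an independent set of size $k$. Moss and Noel [16] introduced its counting analogue, the balanced Ramsey multiplicity constant
$$c(H_1,H_2)=\max_{0\le\alpha\le2}\ \min_W\ \big[\alpha\,t(H_1,W)+(2-\alpha)\,t(H_2,1-W)\big],$$
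where $W$ ranges over graphons and $t$ is homomorphism density. They asked how $c(K_s,K_k)$ behaves for fixed $s$ as $k\to\infty$.

**Previous results.** Ajtai, Komlós and Szemerédi [1] proved $r(s,k)=O(k^{s-1}/\log^{s-2}k)$, and Kim [12] matched this for $s=3$. Mattheus and Verstraete [15] proved $r(4,k)=\Omega(k^3/\log^4k)$, and Bradač [5] determined the power of $k$ for every $s$. Two OpenAI preprints [18] determined the exponent of the logarithm up to $o(1)$ for $s\ge5$. Building on these, Chen [7] and Lin and Zhang [14] obtained the best previous bound for $s=4$:
$$r(4,k)\ge \frac{k^3}{(\log k)^{2+o(1)}}.$$
The order of magnitude of $r(s,k)$ was not known for any $s\ge4$.

For multiplicity, a theorem of Andrades, Campos and Morris [4] implies $c(K_3,K_k)^{1/k}=\Theta(\log k/k)$. They also determined the order of $r(3,\dots,3,k)$. For $K_4$, the known constructions and independent-set counts give $c(K_4,K_k)^{1/k}=O(\log^4k/k^2)$.

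**New results.**

**Theorem 1.** *We have*
$$r(4,k)=\Theta\!\left(\frac{k^3}{\log^2k}\right).$$
*More generally, fix $s_1,\dots,s_m\in\{3,4\}$ and let $\Sigma=\sum_i(s_i-2)$. Then the multicolour Ramsey number satisfies $r(s_1,\dots,s_m,k)=\Theta(k^{\Sigma+1}/\log^{\Sigma}k)$.*

**Theorem 2.** *We have $c(K_4,K_k)^{1/k}=\Theta(\log^2k/k^2)$.*

An *independent $k$-tuple* is a sequence of $k$ vertices, with repetitions allowed, no two of which are adjacent. Write $J$ for the all-ones matrix and $\|\cdot\|$ for the operator norm. The main new ingredient is the following.

**Theorem 3.** *For every $\gamma>0$ there is $C$ with the following property. Let $G$ be a graph on $n\ge C$ vertices whose adjacency matrix $A$ satisfies $\|A-pJ\|\le\lambda$, where $0<p\le n^{-\gamma}$ and $\lambda\ge1$. If $k\ge Cp^{-1}\log n$, then $G$ has at most $(8\lambda/p)^k$ independent $k$-tuples.*

Alon and Rödl [3] proved a bound of this form for $k\ge Cp^{-1}\log^2n$; see also [17]. Their argument locates an independent set by naming about $p^{-1}\log n$ of its vertices, each at a cost of $\log n$ bits. We show that a nearly independent set of size comparable to $\lambda/p$ can be located by naming only $O(1/p)$ vertices.

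To do so, we repeatedly improve an approximation to the set, using a score computed from a few samples. Multiplying the outcomes of several independent samples makes the noise in this score almost uncorrelated. Consequently, halving the size of the approximation becomes so cheap that the costs of all the halvings form a convergent series.

**Sources of ideas.** Describing a sparse configuration by a score computed from Poisson samples is an idea we owe to the work [18] on projective spaces. The iteration is motivated by message passing for hidden cliques [9]. Section 2 uses the Kleitman–Winston algorithm [13]. The existence of sufficiently pseudorandom $K_4$-free graphs, constructed in the split Cayley hexagon, is due to Han, Ihringer and Van Maldeghem [10]. In Section 4 we prove the version of their result that we need.

## 2. Reducing Theorem 3 to an approximation statement

In Sections 2 and 3, $G$ is as in Theorem 3, $\Omega$ is its vertex set, $n$ is large, and implicit constants depend only on $\gamma$. Logarithms are natural. Put
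$$\sigma=\lambda/p,\qquad \ell=p^{-1}\log n,\qquad a_{xh}=A_{xh}-p.$$
We may assume $\sigma\le n$, since otherwise the theorem is trivial. In particular $p\ge1/n$.

For a probability measure $\nu$ on $\Omega$, let $w_\nu(h)=\nu(N(h))/p$. Applying $A-pJ$ to $\nu$ gives
$$\sum_{h\in\Omega}(w_\nu(h)-1)^2\le\sigma^2\max_y\nu(y).\tag{1}$$

Call a nonempty set $S$ *sparse* if each of its vertices has at most $p|S|/20$ neighbours in $S$. Applying (1) to the uniform measure on $S$ shows that every sparse set has size at most $2\sigma$.

**Proposition 4.** *For every $D\ge2$ there is a family $\mathcal V_D$ of at most $D^{O(\ell)}$ subsets of $\Omega$ with the following property. For every sparse $S$ with $|S|\ge\sigma/D$, some $V\in\mathcal V_D$ satisfies*
$$|V|\le D^{O(1)}|S|,\qquad |V\cap S|\ge D^{-O(1)}|S|.$$

*Proof of Theorem 3 from Proposition 4.* Call a tuple of vertices *$D$-good* if it has no neighbour in some sparse set of size at least $\sigma/D$. We first show that, for $f\le20\ell$,
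$$\#\{D\text{-good }f\text{-tuples}\}\le D^{O(\ell)}\sigma^f.\tag{2}$$

For each good tuple, choose a witnessing set $S$ and a corresponding $V\in\mathcal V_D$. Put $T=V\cap S$ and $m=\lceil4\ell\rceil$. By (1), at most $4\sigma^2/|T|\le D^{O(1)}\sigma$ vertices have fewer than $p|T|/2$ neighbours in $T$. With probability at least $1-ne^{-pm/2}\ge1/2$, a uniformly random sequence in $T^m$ contains a neighbour of every other vertex.

Thus, for a proportion at least $\frac12(|T|/|V|)^m\ge D^{-O(\ell)}$ of the sequences in $V^m$, the set of vertices with no neighbour in the sequence has size at most $D^{O(1)}\sigma$ and contains our tuple. By double counting, at most $D^{O(\ell)}(D^{O(1)}\sigma)^f$ good tuples correspond to any one $V$. Summing over $V$ proves (2).

Now take an independent $k$-tuple, with underlying set $I$. Fix an order on $\Omega$, and start with $S=\Omega$ and $P=\emptyset$. While some vertex of $S$ has more than $p|S|/20$ neighbours in $S$, take the first such vertex $x$.

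- If $x\notin I$, delete $x$ from $S$.
- If $x\in I$, add $x$ to $P$ and delete $N(x)$ from $S$.

At the end, $S$ is sparse, $P\subseteq I\subseteq S$, and no vertex of $P$ has a neighbour in $S$. Each addition to $P$ multiplies $|S|$ by at most $1-p/20$, so $f=|P|\le20\ell$. Running the algorithm with $P$ in place of $I$ gives the same decisions, so $P$ determines $S$.

Choose $D\in\{2,4,8,\dots\}$ with $\sigma/D\le|S|\le4\sigma/D$. The $k$-tuple is specified by the positions where the elements of $P$ first occur, the $D$-good tuple in those positions, and $k-f$ elements of $S$. By (2), the number of independent $k$-tuples is at most
$$\sum_D2^k\max_{f\le20\ell}D^{O(\ell)}\sigma^f(4\sigma/D)^{k-f}\le(8\sigma)^k\sum_DD^{O(\ell)-k}.$$
The last sum is at most $1$ when $k\ge C\ell$ and $C$ is large. ∎

## 3. Proof of Proposition 4

### 3.1 Recipes

Fix an integer $b\ge2$, depending only on $\gamma$, such that $(2p)^b\le n^{-2}$. Fix an odd integer $j\ge\max\{35,5b+6\}$.

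A *cell* is the common neighbourhood of $b$ vertices, not necessarily distinct. A *basic set* is $\Omega$ or a union of at most $\lceil1/p\rceil$ cells. A *recipe* starts from a basic set and applies operations of two kinds.

**Thinning.** Given a list $Y$ of vertices, replace $V$ by $V\setminus N(Y)$.

**Scoring.** The data are numbers $\delta,\tau\in\{2^i:i\in\mathbb Z,\ |i|\le n\}$ and lists $Y_1,\dots,Y_j,Y_1',\dots,Y_j'$. Define
$$g_h=\prod_{i=1}^j\big(\mathbf 1[Y_i\cap N(h)=\emptyset]-e^{-\delta}\big),\qquad \phi_V(x)=-\sum_{h\in V}a_{xh}g_h .$$
Define $\phi'_V$ in the same way from the primed lists. Replace $V$ by
$$\{x\in\Omega:\phi_V(x)\ge\tau\text{ and }\phi'_V(x)\ge\tau\}.$$

The *length* of a recipe is its number of operations plus the number of vertices it lists, including those defining its cells. There are $n^{O(L)}$ recipes of length at most $L$, for $L\ge1$. We take $\mathcal V_D$ to consist of the outputs of all recipes of length at most a sufficiently large constant times $p^{-1}\log D$. Then $|\mathcal V_D|\le D^{O(\ell)}$.

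Fix a sparse set $S$ of size $s\ge\sigma/D$, so that $\lambda\le Dps$. For $V\subseteq\Omega$ put
$$\theta(V)=\frac{|V\cap S|}s,\qquad \Phi(V)=\theta(V)^{-4}\Big(1+\frac{|V|}s\Big),$$
with $\Phi(V)=\infty$ if $V\cap S=\emptyset$. It suffices to find a recipe of length $O(p^{-1}\log D)$ whose output satisfies $\Phi\le D^{O(1)}$.

Let $R$ be the minimum of $\Phi$ over basic sets. Then $R\le n+1$.

Let $\mu$ be uniform on $S$ and write $u_h=w_\mu(h)$. By sparseness and (1),
$$u_h\le\tfrac1{20}\quad(h\in S),\qquad \sum_h(u_h-1)^2\le D^2s.\tag{3}$$

A *sample of rate $t$ from $\nu$* is a list of independent $\nu$-distributed vertices whose length is Poisson with mean $t/p$. It avoids a set $X$ with probability $e^{-t\nu(X)/p}$. The following observation lets us fix an outcome of such samples.

**Lemma 5.** *Let a random set $V'$ be produced from independent samples of total mean length $\Lambda$. Suppose $|V'\cap S|\le s_1$ always, and $\mathbb E|V'\cap S|\ge2\pi s_1$, where $\pi,s_1>0$. Then some outcome has*
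$$|V'\cap S|\ge\pi s_1,\qquad |V'|\le3\,\mathbb E|V'|/\pi,$$
*and total sample length at most $2\Lambda+\log(3/\pi)$.*

*Proof.* The first inequality holds with probability at least $\pi$. By Markov's inequality, the second fails with probability at most $\pi/3$. So does the third, since $\mathbb P(\mathrm{Po}(\Lambda)\ge2\Lambda+x)\le e^{-x}$. ∎

### 3.2 Weak correlations

The minimality of $R$ implies that a large part of $S$ is not concentrated on any cell.

**Lemma 6.** *There is $S'\subseteq S$ with $|S'|\ge s/2$ such that, for every cell $X$ and every $\alpha\in\{\frac14,\frac18,\dots\}$,*
$$|X\cap S'|\le\alpha ps+\frac{2|X|}{\alpha^4R}.\tag{4}$$

*Proof.* Start with $S'=S$. While some pair $(X,\alpha)$ violates (4), delete $X\cap S'$ from $S'$ and charge the deleted vertices to $\alpha$. A violation implies
$$\alpha^{-4}<R/2,\qquad |X\cap S'|>\alpha ps,\qquad |X|<\tfrac12\alpha^4R\,|X\cap S'|,$$
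where the first inequality uses $|X\cap S'|\le|X|$.

Suppose the charge to some $\alpha$ reaches $\alpha s$. At the first such moment, let $V$ be the union of the cells used for this $\alpha$. There are at most $\lceil1/p\rceil$ of them, so $V$ is basic. Also $\theta(V)\ge\alpha$ and $|V|<\alpha^4Rs/2$. Hence $\Phi(V)<R$, a contradiction. Therefore at most $\sum_\alpha\alpha s=s/2$ vertices are deleted. ∎

Let $\mathcal P$ be the set of probability measures on $S'$ whose atoms are all at most $4/s$. It is nonempty, compact and convex.

**Lemma 7.** *Let $Y$ be a sample of rate $\delta\le1$ from $\nu\in\mathcal P$. Let $\Gamma_{hh'}$ be the covariance of $\mathbf 1[Y\cap N(h)=\emptyset]$ and $\mathbf 1[Y\cap N(h')=\emptyset]$. Then $0\le\Gamma_{hh'}\le1$, and for every $h$,*
$$\sum_{h'\in\Omega}\Gamma_{hh'}^{\,j}=O\!\left(\frac{D^2ps}{R}\right).$$

*Proof.* Write $w=w_\nu(h)$, $w'=w_\nu(h')$ and $z=\nu(N(h)\cap N(h'))/p$. If $w=0$, all these covariances vanish. Otherwise, since $z\le w'$,
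$$0\le\Gamma_{hh'}=e^{-\delta(w+w'-z)}(1-e^{-\delta z})\le\delta ze^{-\delta w}\le\min\{z,z/w\}\le1.$$

Fix $0<t\le1$ and suppose $H=\{h':\Gamma_{hh'}\ge t\}$ is nonempty. Then $w\ge t$, and $z/w\ge t$ for every $h'\in H$. Put $\kappa(y)=|N(y)\cap H|/|H|$. Under $\nu$ conditioned on $N(h)$, the mean of $\kappa$ is at least $t$.

Let $X$ be the cell defined by $b$ independent uniform elements of $H$. Then $\mathbb P(y\in X)=\kappa(y)^b$, and Jensen's inequality gives
$$\mathbb E|X\cap S'|\ge\frac s4\,\mathbb E\nu(X)\ge\frac s4\,pw\,t^b\ge\frac{ps\,t^{b+1}}4.$$
On the other hand, separating the vertices with $\kappa(y)<2p$ from the rest,
$$\mathbb E|X|\le n(2p)^b+4\sum_y(\kappa(y)-p)^2\le\frac1n+\frac{4\lambda^2}{|H|}\le\frac{5\lambda^2}{|H|}.$$

Choose a power of two $\alpha$ with $t^{b+1}/16<\alpha\le t^{b+1}/8$, and take expectations in (4). This gives $\alpha ps\le10\lambda^2/(\alpha^4R|H|)$. Since $\lambda\le Dps$,
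$$|H|=O\big(t^{-5b-5}D^2ps/R\big).$$
Sum over dyadic $t$, using $j\ge5b+6$. ∎

### 3.3 Improving an approximation

**Lemma 8.** *There is a constant $K_1\ge1$ with the following property. Let $V$ have $\theta=\theta(V)$ and $\Phi=\Phi(V)\le R$. Let $\delta\le1$ be a power of two with $D/\delta\le n$. Then one thinning and one scoring, of total length $O(\delta/p+\log n)$, produce a set $V'$ with*
$$\Phi(V')\le(D/\delta)^{K_1}\left(\Phi^{15/16}+\theta^{3/4}\,\frac{\Phi^2}R\right).$$

*Proof.* Write $x\lesssim y$ for $x\le(D/\delta)^{O(1)}y$. This absorbs constant factors because $D/\delta\ge2$. Put $v=|V|+s=\theta^4\Phi s$.

**Step 1: thinning.** Thin $V$ by a sample of rate $\delta$ from $\mu$. A vertex $h$ survives with probability $e^{-\delta u_h}$. By (3), the expected number of vertices lost from $V\cap S$ is at most $\theta s/20$, and
$$\sum_{h:\,u_h>2}u_h^je^{-\delta u_h}\lesssim s.$$
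By Markov's inequality, we can fix a sample of length at most $4\delta/p$ whose surviving set $U$ satisfies
$$|U\cap S|\ge\theta s/2,\qquad \sum_{h\in U:\,u_h>2}u_h^j\lesssim s.\tag{5}$$

**Step 2: choosing the sampling measure.** Let $\beta(w)=e^{-\delta w}-e^{-\delta}$. This function is decreasing, has the sign of $1-w$, and satisfies $|\beta(w)|\le\min\{1,|1-w|\}$ for $w\ge0$.

Let $\Psi$ be an antiderivative of $-\beta^j$. Choose $\nu\in\mathcal P$ minimizing $\sum_{h\in U}\Psi(w_\nu(h))$. Write
$$w_h=w_\nu(h),\qquad\beta_h=\beta(w_h),\qquad F=\sum_{h\in U}(1-w_h)\beta_h^j.$$
Since $j$ is odd, every term of $F$ is at least $|\beta_h|^{j+1}$. For $h\in S$ we have $w_h\le1/5$, and hence $\beta_h\ge\delta/4$. Together with (5) and (1), this gives
$$F\gtrsim\theta s,\qquad\sum_h\beta_h^2\lesssim s.\tag{6}$$

Let $\tau$ be the power of two in $(pF/4,pF/2]$. It lies between $n^{-O(1)}$ and $n^{O(1)}$, so it is an allowed threshold. Score $U$ with parameters $\delta,\tau$ and $2j$ independent samples of rate $\delta$ from $\nu$. Call the output $V'$.

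Since $\mathbb Eg_h=\beta_h^j$, every $\nu'\in\mathcal P$ satisfies
$$\sum_x\nu'(x)\,\mathbb E\phi_U(x)=p\sum_{h\in U}(1-w_{\nu'}(h))\beta_h^j\ge pF.$$
The inequality is the first-order condition for the minimality of $\nu$, in the direction of $\nu'$.

If at least $s/4$ vertices of $S'$ had $\mathbb E\phi_U(x)<pF$, the uniform measure on them would violate this inequality. Hence
$$\mathbb E\phi_U(x)\ge2\tau\quad\text{for at least }s/4\text{ vertices }x\in S.\tag{7}$$

**Step 3: two bounds on the score.** Fix $W\subseteq U$. Since $|g_h|\le1$, we always have $\sum_x\phi_W(x)^2\le\lambda^2|W|$. As $\tau\gtrsim p\theta s$ and $\lambda\le Dps$, it follows that
$$\#\{x:|\phi_W(x)|\ge\tau/2\}\lesssim\theta^{-2}|W|.\tag{8}$$

Call $x$ *typical* if $|N(x)\cap V|\le5Dpv$. Applying $A-pJ$ to $\mathbf 1_V$ shows that the number of atypical vertices is at most $\lambda^2|V|/(4Dpv)^2\le s/16$. For typical $x$,
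$$\sum_{h\in V}a_{xh}^2\le\sum_{h\in V}|a_{xh}|\lesssim pv.$$

Independence of the samples gives
$$|\mathbb E\,g_hg_{h'}|=|\Gamma_{hh'}+\beta_h\beta_{h'}|^j\le2^j\big(\Gamma_{hh'}^{\,j}+|\beta_h|^j|\beta_{h'}|^j\big).$$
Put $\psi_W(x)=\sum_{h\in W}|a_{xh}||\beta_h|^j$. Using $2|a_{xh}a_{xh'}|\le a_{xh}^2+a_{xh'}^2$ and Lemma 7, we obtain for every typical $x$
$$\mathbb E\phi_W(x)^2\lesssim\frac{ps}R\,pv+\psi_W(x)^2\lesssim\tau^2\frac\Phi R+\psi_W(x)^2.\tag{9}$$

**Step 4: many vertices of $S$ pass the test.** Put $\zeta=\theta^{1/32}$, so that $\zeta^{j-2}\le\theta$. Splitting according to whether $|\beta_h|\ge\zeta$, and using (6),
$$\sum_{h\in U}|\beta_h|^j\le F/\zeta+\zeta^{j-2}\sum_h\beta_h^2\lesssim F/\zeta.$$
Splitting according to whether $u_h\le2/\zeta$, and using (5),
$$\sum_{h\in U}u_h|\beta_h|^j\le\frac2\zeta\sum_{h\in U}|\beta_h|^j+\zeta^{j-1}\sum_{h\in U:\,u_h>2}u_h^j\lesssim F/\zeta^2.$$
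Therefore
$$\frac1s\sum_{x\in S}\psi_U(x)\le p\sum_{h\in U}(1+u_h)|\beta_h|^j\lesssim\tau\theta^{-1/16}.$$

From the vertices in (7), discard those that are atypical and those where $\psi_U$ exceeds 16 times this average. At least $s/8$ remain. By (9) and $\Phi\le R$, each remaining $x$ has $\mathbb E\phi_U(x)^2\lesssim\tau^2\theta^{-1/8}$. The Cauchy–Schwarz inequality gives
$$2\tau\le\mathbb E\phi_U(x)\le\tau+\sqrt{\mathbb E\phi_U(x)^2\cdot\mathbb P(\phi_U(x)\ge\tau)},$$
so $\mathbb P(\phi_U(x)\ge\tau)\gtrsim\theta^{1/8}$. The primed score is an independent copy, so
$$\mathbb E|V'\cap S|\gtrsim\theta^{1/4}s.\tag{10}$$

**Step 5: few vertices pass in total.** Let $W=\{h\in U:|\beta_h|\le\Phi^{-1/16}\}$. By (6), $|U\setminus W|\lesssim\Phi^{1/8}s$. Every $x\in V'$ belongs to at least one of three classes:

1. $x$ is atypical.
2. One of $\phi_{U\setminus W}(x)$ and $\phi'_{U\setminus W}(x)$ is at least $\tau/2$.
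3. $x$ is typical, and both $\phi_W(x)$ and $\phi'_W(x)$ are at least $\tau/2$.

The first class has size at most $s/16$. By (8), the second has size $\lesssim\theta^{-2}\Phi^{1/8}s$.

For the third, put $Q(x)=\mathbb P(\phi_W(x)\ge\tau/2)$. By (8),
$$\sum_xQ(x)\lesssim\theta^{-2}v=\theta^2\Phi s.$$
For typical $x$ we have $\psi_W(x)\lesssim\Phi^{-j/16}pv\lesssim\tau/\Phi$. Hence (9) and Markov's inequality give $Q(x)\lesssim\Phi/R+1/\Phi$. The expected size of the third class is thus
$$\sum_{x\text{ typical}}Q(x)^2\lesssim\theta^2s\,(\Phi^2/R+1).$$
Altogether,
$$\mathbb E|V'|\lesssim s\big(\theta^{-2}\Phi^{1/8}+\theta^2\Phi^2/R\big).\tag{11}$$

**Step 6: fixing the samples.** By (10), Lemma 5 applies with $s_1=s$ and some $\pi\gtrsim\theta^{1/4}$. Since $\pi\ge n^{-O(1)}$, the chosen lists have total length $O(\delta/p+\log n)$. By (11),
$$\Phi(V')\lesssim\theta^{-5/4}\big(\theta^{-2}\Phi^{1/8}+\theta^2\Phi^2/R\big).$$
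Finally, $\theta^{-4}\le\Phi$ gives $\theta^{-13/4}\Phi^{1/8}\le\Phi^{15/16}$. ∎

### 3.4 The iteration

Put $K=16(K_1+2)$, and let $K_2$ be a sufficiently large constant. Choose a basic set $V_0$ with $\Phi(V_0)=R$. Its recipe has length $O(1/p)$. If $R\le D^{K_2}$ we are done, so assume $R>D^{K_2}$. In particular $D\le n$.

**Reaching $\Phi\le R/D^K$.** Write $\theta=\theta(V_0)$. If $\theta^{-4}\ge\sqrt R$, Lemma 8 with $\delta=1$ gives a set with
$$\Phi\le2D^{K_1}R^{15/16}\le R/D^K.$$

Otherwise, thin $V_0$ by a sample of rate $t\ge1$ from $\mu$. By (3), the resulting set $V$ satisfies
$$\mathbb E|V\cap S|\ge e^{-t/20}\theta s,\qquad\mathbb E|V|\le e^{-t/2}|V_0|+4D^2s.$$
Apply Lemma 5 with $s_1=\theta s$ and $\pi=e^{-t/20}/2$. We obtain a list of length $O(t/p)$ for which
$$\Phi(V)=O\big(e^{-t/4}R+e^{t/4}D^2\sqrt R\big).$$
This is at most $R/D^K$ if $t$ is a large constant multiple of $\log D$ and $K_2$ is then chosen large enough. In both cases the recipe so far has length $O(p^{-1}\log D)$.

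**Halving.** While $D^K<\Phi\le R/D^K$, put
$$\rho=\Phi/R+\Phi^{-1/16},$$
and let $\delta$ be the least power of two that is at least $D(2\rho)^{1/K_1}$. Our choice of $K$ gives $2\rho\le D^{-K_1}$, so $\delta\le1$. Also $D/\delta\le\Phi^{1/16}\le n$. Lemma 8 therefore produces a set $V'$ with
$$\Phi(V')\le(D/\delta)^{K_1}\rho\,\Phi\le\Phi/2.$$
After $O(\log n)$ rounds we reach $\Phi\le D^K$.

In each round,
$$\delta\le2D(2\Phi/R)^{1/K_1}+2D(2\Phi^{-1/16})^{1/K_1}.$$
Both terms are at most $2$ in every round. From one round to the next, the first decreases and the second increases by at least a fixed factor. Hence the sum of $\delta$ over all rounds is $O(1)$.

The rounds therefore add length $O(1/p+\log^2n)$, which is $O(1/p)$ because $p\le n^{-\gamma}$. This proves Proposition 4, and with it Theorem 3. ∎

## 4. Pseudorandom $K_4$-free graphs

We claim no novelty for the next statement, which is a version of the theorem of Han, Ihringer and Van Maldeghem [10]. It allows more vertices than theirs, which is harmless here and permits a short proof. Replacing cliques by bipartite graphs follows [8, 15].

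**Proposition 9.** *For every prime power $q\equiv2\pmod3$ there is a $K_4$-free graph on $n=\Theta(q^7)$ vertices with $\|A-pJ\|\le\lambda$, where $p=\Theta(1/q)$ and $\lambda=2pn/q^2$.*

We use the split Cayley hexagon $H(q)$. Its points are the projective points $(a,t,b)\in\mathbb F_q^3\times\mathbb F_q\times\mathbb F_q^3$ on the quadric $a\cdot b=t^2$. Its lines are the lines $\langle(a,t,b),(a',t',b')\rangle$ of that quadric satisfying
$$a\times a'=tb'-t'b,\qquad b\times b'=t'a-ta'.\tag{12}$$

We need the following standard facts; see [19, Chapters 2 and 4] and [6, §6.5].

- The incidence graph is $(q+1)$-regular and has girth 12. There are $N=(q+1)(q^4+q^2+1)$ lines.
- Points at distance at most 4 in the incidence graph are orthogonal with respect to the quadric.
- The collineation group is transitive on ordinary hexagons (12-cycles of the incidence graph) with a distinguished incident point–line pair.
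- Let $B$ be the adjacency matrix of the graph joining distinct lines that meet. Its eigenvalues are $q(q+1)$, with multiplicity one, and $2q-1$, $-1$, $-q-1$.

Call two lines *linked* if they are disjoint and some line of $H(q)$ meets both. By the girth condition, this *transversal* is unique.

**Lemma 10.** *If $q\equiv2\pmod3$, then among any four pairwise linked lines, some three have a common transversal.*

*Proof.* Let the lines be $L_1,L_2,L_3,L$. We may assume that the three transversals of pairs among $L_1,L_2,L_3$ are distinct. These six lines give a closed walk of length 12 in the incidence graph. Each transversal occurs once in it, between two distinct points, so the walk contains a cycle. By the girth condition, the walk is an ordinary hexagon.

Put $x_i=(e_i,0,0)$ and $y_i=(0,0,e_i)$, with indices modulo 3. The six lines $\langle x_i,y_{i'}\rangle$ with $i\ne i'$ form an ordinary hexagon. By transitivity, we may assume $L_i=\langle x_i,y_{i+1}\rangle$.

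Choose a basis $(a,0,b),(a',t',b')$ of $L$ with $t'\in\{0,1\}$, and form the matrix
$$X=ab'^{\mathsf T}-a'b^{\mathsf T}.$$

- If $t'=1$, then (12) gives $b=a'\times a$ and $a=b\times b'$. Thus $a,b\ne0$ and $a\cdot b=a'\cdot b=a\cdot b'=0$, while $a'\cdot b'=1$. Hence $X^2=-ab^{\mathsf T}\ne0$ and $X^3=0$.
- If $t'=0$, then (12) lets us choose the basis in the form $(a,0,0),(0,0,b')$, with $a\cdot b'=0$. Hence $X=ab'^{\mathsf T}\ne0$ and $X^2=0$.

The point where $L$ meets its transversal with $L_i$ is orthogonal to $x_i$ and $y_{i+1}$. Therefore
$$X_{i+1,i}=a_{i+1}b'_i-a'_{i+1}b_i=0\qquad(i=1,2,3).$$
Writing $d_i=X_{ii}$, the characteristic polynomial of $X$ is consequently
$$(z-d_1)(z-d_2)(z-d_3)-X_{12}X_{23}X_{31}.$$
It equals $z^3$, since $X$ is nilpotent. Comparing coefficients gives $d_1+d_2+d_3=0$ and $d_1^2+d_1d_2+d_2^2=0$.

The polynomial $z^2+z+1$ has no root in $\mathbb F_q$, so every $d_i$ is zero. Then $X_{12}X_{23}X_{31}=0$, and by cyclic symmetry we may take $X_{31}=0$. Thus
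$$X^2=X_{12}X_{23}\,e_1e_3^{\mathsf T}.$$

If $t'=0$, then $X$ has a single nonzero entry, which forces $L=L_1$ or $L=L_2$. This is impossible. So $t'=1$, and $a,b$ are multiples of $e_1,e_3$ respectively. Hence $L$ meets $\langle x_1,y_3\rangle$, the transversal of $L_1$ and $L_2$. ∎

*Proof of Proposition 9.* Let $m$ be the least power of two that is at least $q(q+1)$. For each line $L$, assign pairwise orthogonal vectors $\chi_{L,M}\in\{\pm1\}^m$ to the $q(q+1)$ other lines $M$ meeting $L$. Rows of a Hadamard matrix will do.

The vertices are the pairs $(L,i)$ with $i\in[m]$. Join $(L,i)$ and $(L',i')$ when $L,L'$ are linked, with transversal $M$, and $\chi_{L,M}(i)\ne\chi_{L',M}(i')$. By Lemma 10, a $K_4$ would give three pairwise different signs. So the graph is $K_4$-free.

The matrix of the linking relation is $B_2=B^2-(q-1)B-q(q+1)I$. Its row sums are $q^3(q+1)$, and its other eigenvalues are $q^2-2q$, $-q^2$ and $q^2+q$.

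Regard $\chi_{L,M}$ as a vector supported on $\{L\}\times[m]$. Then
$$A=\tfrac12B_2\otimes J_m-\tfrac12E,\qquad E=\sum_M\ \sum_{(L,L')}\chi_{L,M}\chi_{L',M}^{\mathsf T},$$
where the inner sum is over ordered pairs of linked lines with transversal $M$.

The vectors $\chi_{L,M}/\sqrt m$ are orthonormal. On their span, $E/m$ is block diagonal with $0/1$ blocks of order $q(q+1)$, and $E$ vanishes on the orthogonal complement. Hence $\|E\|\le mq(q+1)$. With $n=mN$ and $p=q^3(q+1)/(2N)$, we obtain
$$\|A-pJ\|\le mq(q+1)=2pn/q^2.\qquad∎$$

## 5. Proofs of Theorems 1 and 2

Let $i_k(G)$ be the probability that a uniformly random $k$-tuple of vertices of $G$ is independent. We claim that there is an absolute constant $C_0$ such that, for $s\in\{3,4\}$ and all large $k$, some $K_s$-free graph $G_s$ satisfies
$$i_k(G_s)\le\left(\frac{C_0\log k}k\right)^{(s-2)k}.\tag{13}$$

For $s=4$, let $q$ be the largest odd power of 2 not exceeding $\varepsilon k/\log k$, where $\varepsilon>0$ is a small constant. Then $q\equiv2\pmod3$. Theorem 3, with $\gamma=1/8$, applies to the graph of Proposition 9 and gives $i_k\le(16/q^2)^k$.

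For $s=3$, use Alon's graphs [2]. For $n=2^{3t}$ with $t>1$ and $3\nmid t$, they are triangle-free and regular of degree $\Theta(n^{2/3})$, with all nontrivial eigenvalues $O(n^{1/3})$ in absolute value. Take $n^{1/3}$ comparable to a small constant times $k/\log k$, and apply Theorem 3.

*Proof of Theorem 1.* For each $i\le m$, independently choose a uniformly random map $f_i:[N]\to V(G_{s_i})$. Give a pair $xy$ the first colour $i$ for which $f_i(x)f_i(y)$ is an edge. If there is none, give it colour $m+1$.

Colour $i$ contains no $K_{s_i}$. By (13), the expected number of copies of $K_k$ in colour $m+1$ is at most
$$\left[\frac{eN}k\left(\frac{C_0\log k}k\right)^{\Sigma}\right]^k.$$
This is less than $1$ when $N$ is a sufficiently small constant times $k^{\Sigma+1}/\log^\Sigma k$, which proves the lower bound.

The upper bound $O(k^{\Sigma+1}/\log^\Sigma k)$ is due to Ajtai, Komlós and Szemerédi [1] for $m=1$, and to He and Wigderson [11] in general. ∎

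*Proof of Theorem 2.* The graphon $W$ of $G_4$ has $t(K_4,W)=0$ and $t(K_k,1-W)=i_k(G_4)$. Thus $c(K_4,K_k)\le2\,i_k(G_4)$, and (13) gives the upper bound.

For the lower bound, let $N=r(4,k)$ and let $W$ be any graphon. A $W$-random graph on $N$ vertices always contains $K_4$ or an independent $k$-set, so
$$\binom N4t(K_4,W)+\binom Nkt(K_k,1-W)\ge1.$$
For $k\ge4$, both binomial coefficients are at most $(eN/k)^k$. Taking $\alpha=1$ in the definition of $c$ and using [1],
$$c(K_4,K_k)^{1/k}\ge\frac k{eN}=\Omega\!\left(\frac{\log^2k}{k^2}\right).\qquad∎$$

**Larger cliques.** We do not settle the case $s\ge5$, but Theorem 3 reduces it to a known construction problem. Suppose there are $K_s$-free $(n,d,\lambda)$-graphs with $d=\Theta(n^{1-1/(2s-3)})$ and $\lambda=O(\sqrt d)$, for an infinite sequence of $n$ with bounded consecutive ratios. Then (13) holds for that $s$, and the proofs above give
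$$r(s,k)=\Theta\!\left(\frac{k^{s-1}}{\log^{s-2}k}\right),\qquad c(K_s,K_k)^{1/k}=\Theta\!\left(\Big(\frac{\log k}k\Big)^{s-2}\right).$$
Under the same hypothesis, Mubayi and Verstraete [17] obtained $r(s,k)=\Omega(k^{s-1}/\log^{2s-4}k)$.
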